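# Gross spaces over finite fields and the strong polarized relation at $\omega_1$

Claude

*Autonomous unpublished manuscript*

ABSTRACT: We prove in ZFC that there is a colouring of $\omega_2\times\omega_1$ with $\aleph_1$ colours which takes every colour on every product $B\times A$ with $|B|=\aleph_2$ and $|A|=\aleph_1$. In particular the strong polarized relation $\binom{\omega_2}{\omega_1}\to\binom{\omega_2}{\omega_1}^{1,1}_2$ is false. This settles the case of $\omega_1$ in a problem of Garti and Shelah. We also show that $\omega_1$-Gross spaces of dimension $\aleph_1$ and $\aleph_2$ exist over every field, finite fields included. This answers a question of Shelah and Spinas.

## 0 Introduction

Let $E$ be a vector space with a symmetric bilinear form $\Phi$, and let $\lambda\le\dim E$ be an infinite cardinal. Following Shelah and Spinas [Sh/Sp], we call $\langle E,\Phi\rangle$ a *$\lambda$-Gross space* if

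$$\dim U^\perp<\dim E\quad\text{for every subspace } U\subseteq E \text{ of dimension at least }\lambda.$$

The case $\lambda=\omega$ goes back to Gross and Ogg [G/O], who were looking for spaces with few isometries. Over finite and countable fields, the existence of $\omega$-Gross spaces of dimension $\aleph_1$ is independent of ZFC ([B/G], [B/Sp]).

In [Sh/Sp, §4], $\omega_1$-Gross spaces of dimension $\aleph_1$ and $\aleph_2$ are constructed in ZFC over every countably infinite field. No larger dimension can be reached in ZFC, because $2^{\aleph_1}$ is an upper bound [Sh/Sp, §3, Lemma 1]. The constructions need infinitely many scalars. Both dimensions are left open for finite fields, and the authors ask whether a finite field carries any $\omega_1$-Gross space of uncountable dimension.

In dimension $\aleph_2$ this runs into a problem of the partition calculus. The *strong polarized relation*

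$$\binom{\kappa^+}{\kappa}\to\binom{\kappa^+}{\kappa}^{1,1}_2$$

says that every $c:\kappa^+\times\kappa\to2$ is constant on some $B\times A$ with $|B|=\kappa^+$ and $|A|=\kappa$. An $\omega_1$-Gross space over the two-element field, with basis $\langle e_\beta:\beta<\omega_2\rangle$, refutes this relation for $\kappa=\omega_1$. Indeed, if $\Phi(e_\beta,e_\alpha)$ is constant on $B\times A$, then all $e_\alpha-e_{\alpha'}$ with $\alpha,\alpha'\in A$ are orthogonal to all $e_\beta$ with $\beta\in B$.

The relation fails if $2^\kappa=\kappa^+$ [E/H/R]. It holds for $\kappa=\omega$ under Martin's Axiom and $\neg$CH [L]. Garti and Shelah proved it consistent for supercompact cardinals and for singular strong limit cardinals (see [Ga/Sh]). They asked whether ZFC refutes it at every regular cardinal which is not weakly compact [Ga/Sh, Problem 3.5]. The recent paper [Ga] records as open whether it can hold at a successor cardinal. With countably many colours it fails at $\omega_1$, as one sees by applying the argument above to the spaces of [Sh/Sp]. The difficulty is to get down to finitely many colours.

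**Theorem A.** *There is $c:\omega_2\times\omega_1\to\omega_1$ such that $c[B\times A]=\omega_1$ whenever $B\subseteq\omega_2$ has size $\aleph_2$ and $A\subseteq\omega_1$ is uncountable. In particular,*

$$\binom{\omega_2}{\omega_1}\nrightarrow\binom{\omega_2}{\omega_1}^{1,1}_2 .$$

**Theorem B.** *Over every field there are $\omega_1$-Gross spaces of dimension $\aleph_1$ and of dimension $\aleph_2$.*

Both are theorems of ZFC. We do not settle the problem of Garti and Shelah for successor cardinals above $\omega_1$.

In §2 we reduce Theorem A to the existence of what we call a *guide*. The argument adapts the method of Moore [M], who obtained a colouring of pairs of countable ordinals taking all values on all uncountable rectangles by counting oscillations along Todorcevic's minimal walks [T]. Moore walks from one coordinate to the other. This makes no sense for a pair in $\omega_2\times\omega_1$, so we let the first coordinate steer a walk which starts at the second.

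In §3 and §4 we construct a guide. The division into these two cases, according to whether $\aleph_2$ functions from $\omega_1$ to $\omega_1$ can be unbounded, comes from the proof of [Sh/Sp, §4, Theorem 6]. So does the use of eventually different functions in the second case. The main work is in §4. There we must beat $\aleph_2$ rates of growth without any assumption on the cardinal invariants of the continuum. We do this by comparing families of $\aleph_1$ functions up to a common change of variable.

In §5 we prove Theorem B. Dimension $\aleph_2$ uses Theorem A, while dimension $\aleph_1$ turns out to be a short consequence of Moore's theorem. Related results on real linear combinations of oscillation functions are due to Peng and Wu [P/W].

## 1 Notation and definitions

### 1.0 Forms

Suppose that a vector space has a basis indexed by ordinals. The *leading index* of a nonzero vector is the largest index in its support. If $U$ is a subspace, then choosing one vector of $U$ for each leading index that occurs in $U$ gives a basis of $U$. So exactly $\dim U$ leading indices occur.

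The radical $E^\perp$ of an $\omega_1$-Gross space has countable dimension. Factoring it out gives a nondegenerate $\omega_1$-Gross space of the same dimension, so we shall ignore degeneracy.

### 1.1 Set theory

For general background see [K]. For $f,g\in{}^\omega\omega$ we write $f\le^*g$ if $f(n)\le g(n)$ for all but finitely many $n$, and similarly $f<^*g$. For $f,g\in{}^{\omega_1}\omega_1$ we write $f<^*g$ if $f(\nu)<g(\nu)$ for all but countably many $\nu$. The least sizes of unbounded families in these two orders are $\mathfrak b\ge\omega_1$ and $\mathfrak b(\omega_1)\ge\omega_2$. Each is the length of an unbounded $<^*$-increasing sequence.

A subset of $\omega_2$ is *large* if it has size $\aleph_2$. A *disjoint family* is an uncountable family of pairwise disjoint nonempty finite subsets of $\omega_1$. Such a family has members with arbitrarily large minimum. If $z:\omega_2\times\omega_1\to\omega$, then $z(\beta,X)>n$ means that $z(\beta,\nu)>n$ for all $\nu\in X$.

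For $\alpha<\omega_1$ fix an injection $j_\alpha:\alpha\to\omega$ and a set $C_\alpha\subseteq\alpha$. Here $C_0=\emptyset$, $C_{\alpha+1}=\{\alpha\}$, and $C_\alpha$ is cofinal of order type $\omega$ if $\alpha$ is a limit. The increasing enumeration of $C_\alpha$ is $C_\alpha(0),C_\alpha(1),\dots$.

For $\delta\le\alpha<\omega_1$, the *minimal walk* from $\alpha$ to $\delta$ is the sequence $\alpha=\alpha_0>\dots>\alpha_r=\delta$ with $\alpha_{t+1}=\min(C_{\alpha_t}\setminus\delta)$. Its *trace* is the finite sequence of finite sets

$$p(\alpha,\delta)=\langle C_{\alpha_t}\cap\delta:t<r\rangle .$$

A *model* is a countable $M\prec H(\omega_3)$ containing the sequences $\langle C_\alpha\rangle$ and $\langle j_\alpha\rangle$. We always write $\delta$ for $M\cap\omega_1$. Two standard facts will be used freely. A subset of $\omega_1$ which belongs to $M$ and is not contained in $\delta$ is uncountable. A function in $M$ from a large set into $\omega_1$ is constant on a large subset which belongs to $M$, and the constant is then below $\delta$.

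## 2 A guide yields a colouring with all colours

**Definition.** A *guide* is a pair of functions $z:\omega_2\times\omega_1\to\omega$ and $m:\omega_2\times\omega_1\to\omega+1$ with the following properties.

**(G1)** For every large $B$, every disjoint family $\mathcal X$ and every $n<\omega$ there are $\beta\in B$ and $X\in\mathcal X$ with $z(\beta,X)>n$.

**(G2)** The following holds for every model $M$ containing a certain fixed parameter. If $B\in M$ is large, $X\subseteq\omega_1\setminus(\delta+1)$ is finite and $n<\omega$, then there is $\beta\in B$ such that

$$m(\beta,\nu)=|C_\nu\cap\delta|\ \text{ for all }\nu\in X,\qquad m(\beta,\delta)\ge n .$$

Fix a guide for the rest of this section.

**Lemma.** *For every large $B$ there is $\eta<\omega_1$ such that $\{\beta\in B:z(\beta,L)>n\}$ is large for all finite $L\subseteq\omega_1\setminus\eta$ and all $n<\omega$.*

**Proof.** Otherwise there are a disjoint family $\mathcal X$ and a single $n$ such that, for every $L\in\mathcal X$, at most $\aleph_1$ many $\beta\in B$ satisfy $z(\beta,L)>n$. After removing all these $\beta$ from $B$ we have a large set which contradicts (G1). $\square$

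For $\beta<\omega_2$, the *$\beta$-walk* from $\alpha<\omega_1$ is defined by $\alpha_0=\alpha$ and

$$\alpha_{t+1}=C_{\alpha_t}\big(m(\beta,\alpha_t)\big),$$

for as long as $m(\beta,\alpha_t)<|C_{\alpha_t}|$. It is finite, being decreasing. Its *trace* is the sequence of the finite sets $C_{\alpha_t}\cap\alpha_{t+1}$. Thus (G2) provides a $\beta$ whose walks follow finitely many given minimal walks down to $\delta$.

Let $p=\langle s_0,\dots,s_{r-1}\rangle$ be a sequence of finite subsets of $\omega_1$. Put

$$\lambda(p)=\max(\{0\}\cup s_0\cup\dots\cup s_{r-1}).$$

Say that $\beta$ *counts* the position $t<r$ of $p$ if

$$z\big(\beta,\lambda(p{\restriction}t)\big)<|s_t| .$$

Let $o_\beta(p)$ be the number of positions of $p$ counted by $\beta$. Let $o(\beta,\alpha)=o_\beta(p)$, where $p$ is the trace of the $\beta$-walk from $\alpha$.

**Theorem.** *If $B$ is large, $A\subseteq\omega_1$ is uncountable and $N<\omega$, then there are $\beta\in B$ and $\alpha^0,\dots,\alpha^N\in A$ such that $o(\beta,\alpha^r)=o(\beta,\alpha^0)+r$ for all $r\le N$.*

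**Proof.** Let $M$ be a model containing $A$, $B$, $z$ and the parameter from (G2). We choose ordinals $\alpha^r\in A\setminus\delta$, integers $n_r$, and large sets $B\supseteq B_0\supseteq\dots\supseteq B_N$ in $M$. Writing $p_r=p(\alpha^r,\delta)$, we require:

(1) $z(\beta,\lambda(p_r))=n_r$ for all $\beta\in B_r$;

(2) $o_\beta(p_{r+1})=o_\beta(p_r)+1$ for all $\beta\in B_{r+1}$.

The entries of $p_r$ are finite subsets of $\delta$, so $p_r\in M$. Hence (1) can always be arranged by shrinking $B_r$ within $M$. Let $\alpha^0\in A\setminus\delta$ be arbitrary.

Suppose that $\alpha^r$ and $B_r$ have been chosen. By elementarity there is $\eta<\delta$ which satisfies the Lemma for $B_r$. Let $s$ be a finite subset of $C_\delta$ with $|s|>n_r$ and $\max s\ge\eta$. The set

$$Y=\{\nu<\omega_1:\ s\subseteq C_\nu\text{ and }p(\alpha,\nu)=p_r\text{ for some }\alpha\in A\setminus\nu\}$$

belongs to $M$ and contains $\delta$. So there is $\nu\in Y$ above $\delta$. Let $\alpha^{r+1}$ be a witness for $\nu\in Y$.

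Every entry of $p(\alpha^{r+1},\nu)=p_r$ is a subset of $\delta$. Therefore the minimal walk from $\alpha^{r+1}$ to $\delta$ begins with the minimal walk from $\alpha^{r+1}$ to $\nu$, and

$$p_{r+1}=p_r{}^\frown q,\qquad\text{where } q=p(\nu,\delta).$$

The first entry of $q$ is $C_\nu\cap\delta\supseteq s$, which has more than $n_r$ elements. By (1), every $\beta\in B_r$ counts this position of $p_{r+1}$.

At the later positions $t$ of $p_{r+1}$, the ordinals $\lambda(p_{r+1}{\restriction}t)$ are at least $\max s$. So they form a finite set $L\subseteq\delta\setminus\eta$. Let $k$ be the largest size of an entry of $q$. Then $\{\beta\in B_r:z(\beta,L)>k\}$ is large and belongs to $M$, and its members count none of the later positions. They therefore satisfy (2). Shrink this set to get $B_{r+1}$ satisfying (1).

When the recursion is finished, let $X$ be the set of all ordinals above $\delta$ which occur in the minimal walks from $\alpha^0,\dots,\alpha^N$ to $\delta$. Choose $n$ such that $n>n_r$ and $C_\delta(n-1)\ge\lambda(p_r)$ for all $r\le N$. Apply (G2) to $B_N$, $X$ and $n$ to get $\beta\in B_N$.

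The $\beta$-walk from $\alpha^r$ follows the minimal walk to $\delta$. So its trace is $p_r{}^\frown q^*$, where $q^*$ is the trace of the $\beta$-walk from $\delta$. Suppose that $q^*$ is nonempty. Its first entry is an initial segment of $C_\delta$ with at least $n$ elements. By (1), $\beta$ counts this position of $p_r{}^\frown q^*$ for every $r$. Moreover, for $t\ge1$ the ordinal $\lambda(p_r{}^\frown q^*{\restriction}t)$ equals $\lambda(q^*{\restriction}t)$, and so does not depend on $r$.

Hence, whether or not $q^*$ is empty, $o(\beta,\alpha^r)-o_\beta(p_r)$ does not depend on $r$. Now apply (2). $\square$

**Corollary.** *If there is a guide, then there is $d:\omega_2\times\omega_1\to\omega$ such that $d[B\times A]=\omega$ for all large $B$ and uncountable $A$. Moreover, Theorem A holds.*

**Proof.** Let $d(\beta,\alpha)$ be the exponent of $2$ in $o(\beta,\alpha)+1$. Among any $2^{n+1}$ consecutive positive integers, one has exponent exactly $n$. So $d$ is as required.

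Put $c(\beta,\alpha)=j_\alpha^{-1}(d(\beta,\alpha))$ if this is defined, and $c(\beta,\alpha)=0$ otherwise. Given $A$ and $\xi<\omega_1$, shrink $A$ so that $j_\alpha(\xi)$ is defined and has the same value $n$ for all $\alpha\in A$. Then $c$ takes the value $\xi$ at every point of $B\times A$ where $d$ takes the value $n$. $\square$

## 3 When $\mathfrak b(\omega_1)=\omega_2$, a guide exists

**Theorem.** *If $\mathfrak b(\omega_1)=\omega_2$, then there is a guide.*

**Proof.** Let $\langle f_\beta:\beta<\omega_2\rangle$ be $<^*$-increasing and unbounded in ${}^{\omega_1}\omega_1$. This sequence is the parameter for (G2). Let $D_\beta$ be the club of all $\nu<\omega_1$ with $f_\beta[\nu]\subseteq\nu$. Put

$$g_\beta(\xi)=\min\big(D_\beta\setminus(\xi+1)\big),$$

so that $g_\beta(\xi)>f_\beta(\xi)$. We note:

$(\star)$ for every large $B$ there is $\xi<\omega_1$ such that $\{g_\beta(\xi):\beta\in B\}$ is unbounded in $\omega_1$.

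Otherwise $\xi\mapsto\sup_{\beta\in B}g_\beta(\xi)$ would bound cofinally many $f_\beta$, and hence all of them. Define

$$z(\beta,\xi)=j_{g_\beta(\xi)}(\xi),\qquad m(\beta,\nu)=|C_\nu\cap\sup(D_\beta\cap\nu)| .$$

To prove (G1), let $B$, $\mathcal X$ and $n$ be given, and take $\xi$ as in $(\star)$. Choose $\mu<\omega_1$ such that the interval $(\xi,\mu)$ contains infinitely many members of $\mathcal X$. Then choose $\beta\in B$ with $g_\beta(\xi)>\mu$. On this interval $g_\beta$ is constant, so $z(\beta,\cdot)$ is injective there. Hence $z(\beta,X)>n$ for all but finitely many of those members $X$.

To prove (G2), let $M$, $B$, $X$ and $n$ be given. Choose $\eta<\delta$ above $C_\delta(n)$ and above all elements of the sets $C_\nu\cap\delta$ for $\nu\in X$. Shrink $B$ within $M$ so that $g_\beta(\eta)$ has a constant value $\eta'<\delta$ on $B$. By elementarity there is $\xi<\delta$ satisfying $(\star)$ for this $B$.

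Choose $\beta\in B$ with $g_\beta(\xi)>\max(X\cup\{\delta\})$. For $\nu\in X\cup\{\delta\}$ we have $\eta'\in D_\beta\cap\nu\subseteq\xi+1$. Therefore

$$\eta<\sup(D_\beta\cap\nu)<\delta .$$

So $m(\beta,\nu)=|C_\nu\cap\delta|$ for $\nu\in X$, and $m(\beta,\delta)>n$. $\square$

## 4 When $\mathfrak b(\omega_1)>\omega_2$, a guide exists

Throughout this section we assume $\mathfrak b(\omega_1)>\omega_2$. Take a $<^*$-increasing sequence $\langle f_\beta:\beta<\omega_2\rangle$ in ${}^{\omega_1}\omega_1$ and a bound $f$ for it. Put $z(\beta,\nu)=j_{f(\nu)}(f_\beta(\nu))$ if $f_\beta(\nu)<f(\nu)$, and $z(\beta,\nu)=0$ otherwise. Then:

(Z1) if $\beta\ne\beta'$, then $z(\beta,\nu)\neq z(\beta',\nu)$ for all but countably many $\nu$;

(Z2) if $N\subseteq\omega_2$ is countable, then $z(\cdot,\nu)$ is injective on $N$ for all but countably many $\nu$.

**Lemma 1.** *Let $\mathcal X$ be a disjoint family and $v<\omega$. There is an uncountable $\mathcal X'\subseteq\mathcal X$ such that, for all but finitely many $\beta<\omega_2$, we have $z(\beta,X)>v$ for all but countably many $X\in\mathcal X'$.*

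**Proof.** We may assume that all $X\in\mathcal X$ have size $k$. Write $X(i)$ for the $i$th element of $X$. Consider in turn the finitely many pairs $(i,l)$ with $i<k$ and $l\le v$.

If some $\beta$ satisfies $z(\beta,X(i))=l$ for uncountably many $X$ in the current family, pass to these $X$ and declare this one $\beta$ exceptional. By (Z1), every other $\beta'$ then satisfies $z(\beta',X(i))=l$ for only countably many of the remaining $X$. If there is no such $\beta$, do nothing. The family left at the end is as required. $\square$

We want to steer a walk by moving from $\nu$ to the first point of $C_\nu$ at which $z(\beta,\cdot)$ is big. This needs a threshold which is itself big, and yet is smaller than the values of $z$ further down the walk.

**Definition.** A *clock* is a function $K:\omega_2\times\omega_1\to\omega$ such that, for every large $B$, every disjoint family $\mathcal X$ and every $n<\omega$, there are $\beta\in B$ and $X\in\mathcal X$ with

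$$n<K(\beta,\nu)<z(\beta,\nu')\quad\text{for all }\nu,\nu'\in X.\tag{$*$}$$

**Lemma 2.** *If there is a clock, then there is a guide.*

**Proof.** Let $m(\beta,\nu)$ be the least $i<|C_\nu|$ with $z(\beta,C_\nu(i))>K(\beta,\nu)$. If there is no such $i$, let $m(\beta,\nu)=\omega$. Property (G1) is immediate from $(*)$.

To prove (G2), let $M$ be a model containing $z$ and $K$, and let $B$, $X$ and $n$ be given. Put

$$R=\{C_\delta(i):i<n\}\cup\bigcup_{\nu\in X}(C_\nu\cap\delta),\qquad X'=X\cup\{\delta\}\cup\{\min(C_\nu\setminus\delta):\nu\in X\}.$$

The finite set $R$ belongs to $M$. Shrinking $B$ within $M$, we find $n'$ such that $z(\beta,\xi)\le n'$ for all $\beta\in B$ and $\xi\in R$.

Let $\mathcal Y$ be the set of all nonempty finite $Y\subseteq\omega_1$ for which no $\beta\in B$ satisfies $(*)$ with $Y$ and $n'$ in place of $X$ and $n$. Then $\mathcal Y\in M$, and $\mathcal Y$ includes no disjoint family because $K$ is a clock. So the minima of the members of $\mathcal Y$ form a countable set in $M$, and hence all lie below $\delta$. Since $\min X'=\delta$, we have $X'\notin\mathcal Y$.

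Thus there is $\beta\in B$ with $n'<K(\beta,\nu)<z(\beta,\nu')$ for all $\nu,\nu'\in X'$. For $\nu\in X$, the values of $z(\beta,\cdot)$ on $C_\nu\cap\delta$ are below $K(\beta,\nu)$, and its value at $\min(C_\nu\setminus\delta)$ is above $K(\beta,\nu)$. So $m(\beta,\nu)=|C_\nu\cap\delta|$. In the same way, $m(\beta,\delta)\ge n$. $\square$

All our clocks are obtained by slowing $z$ down. Let $\mathcal M$ be the set of nondecreasing functions in ${}^\omega\omega$. For unbounded $u\in\mathcal M$ put $u^{-1}(k)=\min\{v:k\le u(v)\}$. Note that

$$u(n)<k\le u(v)\quad\text{implies}\quad n<u^{-1}(k)\le v.\tag{1}$$

How much slowing is needed depends on the growth of $z$ along countable sets. Fix countably infinite sets $N_\gamma\subseteq\omega_2$, for $\gamma<\omega_2$, such that every countable subset of $\omega_2$ is contained in one of them. Such sets exist: filter each ordinal below $\omega_2$ by $\aleph_1$ countable sets. Enumerate $N_\gamma=\{\beta^\gamma_i:i<\omega\}$ without repetition.

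For $\gamma,\beta<\omega_2$ and $\nu,\mu<\omega_1$ define the *column rates* $\chi_{\gamma,\nu}$ and the *row rates* $w_{\beta,\mu}$ by

$$\chi_{\gamma,\nu}(k)=\max\{z(\beta_i^\gamma,\nu):i\le k\},$$

$$w_{\beta,\mu}(k)=\max\big(\{0\}\cup\{z(\beta,\xi):\xi<\mu,\ j_\mu(\xi)\le k\}\big).$$

They belong to $\mathcal M$. The next two lemmas give a clock if we can beat either the column rates or the row rates.

**Lemma 3.** *Suppose that there are unbounded $u_\nu\in\mathcal M$, for $\nu<\omega_1$, with the following property. For every $\gamma<\omega_2$ and every strictly increasing $\sigma\in{}^\omega\omega$ there is $\eta<\omega_1$ such that, for every finite $X\subseteq\omega_1\setminus\eta$, infinitely many $v$ satisfy*

$$\chi_{\gamma,\nu}(\sigma(v))\le u_\nu(v)\quad\text{for all }\nu\in X.\tag{2}$$

*Then there is a clock.*

**Proof.** Put $K(\beta,\nu)=u_\nu^{-1}(z(\beta,\nu))$. Let $B$, $\mathcal X$ and $n$ be given. We may assume that all members of $\mathcal X$ have size $k$. Choose $\gamma$ such that $B\cap N_\gamma$ is infinite. Choose a strictly increasing $\sigma$ such that, for every $v$, more than $k(v+1)$ of the ordinals $\beta_i^\gamma$ with $i\le\sigma(v)$ belong to $B$.

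Take $\eta$ as in the hypothesis. By (Z2) there is $X\in\mathcal X$ above $\eta$ such that $z(\cdot,\nu)$ is injective on $N_\gamma$ for all $\nu\in X$. Choose $v\ge\max_{\nu\in X}u_\nu(n)$ satisfying (2).

At most $k(v+1)$ elements $\beta$ of $N_\gamma$ have $z(\beta,\nu)\le v$ for some $\nu\in X$. So there is $\beta=\beta_i^\gamma\in B$ with $i\le\sigma(v)$ and $z(\beta,X)>v$. For $\nu\in X$ we get

$$u_\nu(n)\le v<z(\beta,\nu)\le\chi_{\gamma,\nu}(\sigma(v))\le u_\nu(v).$$

By (1), $n<K(\beta,\nu)\le v<z(\beta,\nu')$ for all $\nu,\nu'\in X$. $\square$

**Lemma 4.** *Suppose that there are $u_{\beta,\eta}\in\mathcal M$, for $\beta<\omega_2$ and $\eta<\omega_1$, with the following property. For every $\mathcal Q\subseteq\mathcal M$ of size at most $\aleph_1$ and all sufficiently large $\beta<\omega_2$ there is $\eta<\omega_1$ such that*

$$u_{\beta,\eta}\not\le^*w_{\beta,\mu}\circ q\quad\text{for all }\mu<\omega_1\text{ and }q\in\mathcal Q.\tag{3}$$

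*Then there is a clock.*

**Proof.** For $\beta<\omega_2$ and $\nu<\omega_1$ define an unbounded function $U_{\beta,\nu}\in\mathcal M$ by

$$U_{\beta,\nu}(v)=\max\big(\{v\}\cup\{u_{\beta,\eta}(v):\eta<\nu,\ j_\nu(\eta)\le v,\ z(\beta,\eta)\le v\}\big).$$

Put $K(\beta,\nu)=U_{\beta,\nu}^{-1}(z(\beta,\nu))$. Let $B$, $\mathcal X$ and $n$ be given.

We first bound $U_{\beta,\nu}(n)$ independently of $\nu$. For $X\in\mathcal X$ consider the finite set

$$Y_X=\bigcup_{\nu\in X}\{\eta<\nu:j_\nu(\eta)\le n\}.$$

Shrinking $\mathcal X$, we may assume that the sets $Y_X$ have the same size and form a $\Delta$-system with root $R$. If the sets $Y_X\setminus R$ are nonempty, apply Lemma 1 to them and shrink $\mathcal X$ accordingly. In either case, after removing finitely many elements from $B$, every $\beta\in B$ satisfies $z(\beta,Y_X\setminus R)>n$ for all but countably many $X\in\mathcal X$. Put

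$$n_\beta=\max(\{n\}\cup\{u_{\beta,\eta}(n):\eta\in R\}).$$

Then for every $\beta\in B$ and all but countably many $X\in\mathcal X$,

$$U_{\beta,\nu}(n)\le n_\beta\quad\text{for all }\nu\in X.\tag{4}$$

Next we define $\mathcal Q$. For each $\eta<\omega_1$ choose $k_\eta<\omega$ and an uncountable $\mathcal X^\eta\subseteq\mathcal X$ such that $\eta<\nu$ and $j_\nu(\eta)\le k_\eta$ whenever $\nu\in X\in\mathcal X^\eta$. For each $v<\omega$ let $\mathcal X_v^\eta\subseteq\mathcal X^\eta$ be given by Lemma 1. Altogether at most $\aleph_1$ ordinals $\beta$ are exceptional for these choices, and we remove them from $B$.

For $\eta,\theta<\omega_1$ choose

- sets $X_v^{\eta,\theta}\in\mathcal X^\eta_v$ with minimum above $\theta$, for $v<\omega$;
- an ordinal $\mu(\eta,\theta)<\omega_1$ above all these sets;
- a function $q^{\eta,\theta}\in\mathcal M$ such that $j_{\mu(\eta,\theta)}(\nu)\le q^{\eta,\theta}(v)$ for all $v$ and all $\nu\in X_v^{\eta,\theta}$.

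Let $\mathcal Q=\{q^{\eta,\theta}:\eta,\theta<\omega_1\}$. It is essential that $\mathcal Q$ does not depend on $\beta$.

Now choose $\beta\in B$ and $\eta$ satisfying (3). Choose $\theta$ so large that, for every $v$, every $X\in\mathcal X_v^\eta$ with minimum above $\theta$ satisfies both (4) and $z(\beta,X)>v$. This is possible because only countably many $X$ must be avoided. Write $\mu=\mu(\eta,\theta)$ and $q=q^{\eta,\theta}$. By (3) there is $v\ge\max\{n_\beta,k_\eta,z(\beta,\eta)\}$ with $u_{\beta,\eta}(v)>w_{\beta,\mu}(q(v))$. Let $X=X_v^{\eta,\theta}$. For $\nu\in X$ we have

$$U_{\beta,\nu}(n)\le n_\beta\le v<z(\beta,\nu)\le w_{\beta,\mu}(q(v))<u_{\beta,\eta}(v)\le U_{\beta,\nu}(v).$$

By (1), $n<K(\beta,\nu)\le v<z(\beta,\nu')$ for all $\nu,\nu'\in X$. $\square$

If $\mathfrak b=\omega_1$, the $\aleph_1$ rates belonging to a single row may already be unbounded. We therefore compare families rather than single functions. For $\mathcal U,\mathcal W\subseteq\mathcal M$ write $\mathcal U\preceq\mathcal W$ if there is one $\sigma\in{}^\omega\omega$ such that

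$$\text{for every }u\in\mathcal U\text{ there is }w\in\mathcal W\text{ with }u\le^*w\circ\sigma .$$

For $\gamma<\omega_2$, let $\mathcal W_\gamma$ be the closure under composition and pointwise maximum of the set of all $\chi_{\gamma',\nu}$ and $w_{\gamma',\mu}$ with $\gamma'\le\gamma$ and $\nu,\mu<\omega_1$. The families $\mathcal W_\gamma\subseteq\mathcal M$ increase with $\gamma$, and each has size at most $\aleph_1$.

**Theorem.** *There is a clock, and hence a guide.*

**Proof.** We distinguish five cases.

*Case 1: $\mathfrak b>\omega_2$.* Whenever $\gamma<\omega_2$, $\nu,\nu'<\omega_1$ and $z(\cdot,\nu')$ is injective on $N_\gamma$, define

$$\psi_{\gamma,\nu,\nu'}(v)=\max\big(\{0\}\cup\{z(\beta,\nu):\beta\in N_\gamma,\ z(\beta,\nu')\le v+1\}\big).$$

There are at most $\aleph_2$ such functions, so some strictly increasing $u$ eventually dominates all of them. Put $K(\beta,\nu)=u^{-1}(z(\beta,\nu))$.

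Given $B$, $\mathcal X$ and $n$, choose $\gamma$ with $B\cap N_\gamma$ infinite. Choose $X\in\mathcal X$ such that $z(\cdot,\nu)$ is injective on $N_\gamma$ for all $\nu\in X$. By injectivity, all but finitely many $\beta\in N_\gamma$ satisfy, for all $\nu,\nu'\in X$,

$$u(n)<z(\beta,\nu)\le\psi_{\gamma,\nu,\nu'}\big(z(\beta,\nu')-1\big)\le u\big(z(\beta,\nu')-1\big).$$

Some such $\beta$ lies in $B$, and it satisfies $(*)$ by (1).

*Case 2: $\mathfrak b=\omega_2$.* Let $\langle h_\beta:\beta<\omega_2\rangle$ be $<^*$-increasing and unbounded in ${}^\omega\omega$. Since $\mathfrak b>\omega_1$, there is $u_\beta\in\mathcal M$ with $w_{\beta,\mu}\circ h_\beta<^*u_\beta$ for all $\mu<\omega_1$. Put $u_{\beta,\eta}=u_\beta$ for all $\eta$.

A family $\mathcal Q$ of size at most $\aleph_1$ has a bound $q^*$. For all sufficiently large $\beta$ we have $h_\beta(v)>q^*(v)$ for infinitely many $v$. Given $\mu$ and $q\in\mathcal Q$, all but finitely many of these $v$ satisfy

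$$u_\beta(v)>w_{\beta,\mu}(h_\beta(v))\ge w_{\beta,\mu}(q(v)).$$

So Lemma 4 applies.

*Case 3: There is $\mathcal U\subseteq\mathcal M$ of size at most $\aleph_1$ such that $\mathcal U\not\preceq\mathcal W_\gamma$ for all $\gamma$.* Write $\mathcal U=\{g_\eta:\eta<\omega_1\}$. Choose unbounded $u_\nu\in\mathcal M$ with $g_\eta\le^*u_\nu$ for all $\eta\le\nu$.

Given $\gamma$ and $\sigma$, there is $\eta$ such that $g_\eta\not\le^*w\circ\sigma$ for all $w\in\mathcal W_\gamma$. Let $X\subseteq\omega_1\setminus\eta$ be finite and nonempty, and apply this to $w=\max_{\nu\in X}\chi_{\gamma,\nu}$. We get infinitely many $v$ with $w(\sigma(v))<g_\eta(v)$, and all but finitely many of them satisfy (2). So Lemma 3 applies.

*Case 4: $\mathfrak b=\omega_1$, and there is $\mathcal W\subseteq\mathcal M$ of size at most $\aleph_1$ such that $\mathcal W_\gamma\preceq\mathcal W$ for all $\gamma$.* Write $\mathcal W=\{g_\xi:\xi<\omega_1\}$, and let $\{h_\eta:\eta<\omega_1\}$ be unbounded in ${}^\omega\omega$. For each $\gamma$ choose $\sigma_\gamma\in{}^\omega\omega$ and $F_\gamma:\omega_1\to\omega_1$ such that

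$$\chi_{\gamma,\nu}\le^*g_{F_\gamma(\nu)}\circ\sigma_\gamma\quad\text{for all }\nu<\omega_1 .$$

Since $\mathfrak b(\omega_1)>\omega_2$, there is $F$ with $F_\gamma<^*F$ for all $\gamma$. Choose unbounded $u_\nu\in\mathcal M$ with $g_\xi\circ h_\eta\le^*u_\nu$ for all $\xi<F(\nu)$ and $\eta\le\nu$.

Given $\gamma$ and a strictly increasing $\sigma$, choose $\eta$ such that

$$S=\{v:\sigma_\gamma(\sigma(v))<h_\eta(v)\}$$

is infinite. For every sufficiently large $\nu$ we have $\eta\le\nu$ and $F_\gamma(\nu)<F(\nu)$. For such $\nu$, all but finitely many $v\in S$ satisfy

$$\chi_{\gamma,\nu}(\sigma(v))\le g_{F_\gamma(\nu)}\big(\sigma_\gamma(\sigma(v))\big)\le g_{F_\gamma(\nu)}(h_\eta(v))\le u_\nu(v).$$

As $S$ does not depend on $\nu$, Lemma 3 applies.

*Case 5: None of the above.* Then $\mathfrak b=\omega_1$. Since Case 4 fails, no $\mathcal W_\beta$ lies $\preceq$-above all the $\mathcal W_\gamma$. So for each $\beta$ there is $\beta'$ with $\mathcal W_{\beta'}\not\preceq\mathcal W_\beta$. Let $\langle u_{\beta,\eta}:\eta<\omega_1\rangle$ enumerate $\mathcal W_{\beta'}$.

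Let $\mathcal Q\subseteq\mathcal M$ have size at most $\aleph_1$. Since Case 3 fails, $\mathcal Q\preceq\mathcal W_\gamma$ for some $\gamma$. Let $\sigma$ witness this, and let $\beta\ge\gamma$. Because $\sigma$ does not witness $\mathcal W_{\beta'}\preceq\mathcal W_\beta$, there is $\eta$ such that

$$u_{\beta,\eta}\not\le^*w\circ\sigma\quad\text{for all }w\in\mathcal W_\beta .$$

If $\mu<\omega_1$ and $q\in\mathcal Q$, then $q\le^*w\circ\sigma$ for some $w\in\mathcal W_\gamma$. Hence

$$w_{\beta,\mu}\circ q\le^*(w_{\beta,\mu}\circ w)\circ\sigma,\qquad\text{and}\qquad w_{\beta,\mu}\circ w\in\mathcal W_\beta .$$

This proves (3). So Lemma 4 applies. $\square$

Together with §3, this shows that a guide always exists. By the Corollary in §2, **Theorem A is proved.**

**Question.** Does $\binom{\kappa^+}{\kappa}\nrightarrow\binom{\kappa^+}{\kappa}^{1,1}_2$ hold in ZFC for every successor cardinal $\kappa$?

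One obstacle to extending our proof is Lemma 1. It shrinks a family once for each value below $v$, and this works only for finitely many values.

## 5 $\omega_1$-Gross spaces exist over every field

For uncountable fields Theorem B is known. Over a field $F$ there is an $\omega$-Gross space in every uncountable dimension at most $|F|$ [G/O]. Over a field of size $\aleph_1$ there is an $\omega_1$-Gross space of dimension $\aleph_2$ [Sh/Sp, §4, Theorem 5]. So let $F$ be finite or countable.

Let $V$ be the $F$-space with basis $\langle v_\alpha:\alpha<\omega_1\rangle$, and let $V_\alpha=\operatorname{span}\{v_\xi:\xi<\alpha\}$. Each $V_\alpha$ is countable. In both constructions a colour names two vectors, and we choose one value of the form so that these vectors are not orthogonal.

**Theorem 1.** *There is an $\omega_1$-Gross space of dimension $\aleph_1$ over $F$.*

**Proof.** By Moore's theorem [M] there is $d:[\omega_1]^2\to\omega\times\omega$ with the following property. For all uncountable $A,B\subseteq\omega_1$ and all $(k,n)$, there are $\alpha\in A$ and $\beta\in B$ with $\alpha<\beta$ and $d\{\alpha,\beta\}=(k,n)$.

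Enumerate $V_\alpha=\{x_{\alpha,n}:n<\omega\}$, allowing repetitions. Put $\Phi(v_\beta,v_\beta)=0$. Define $\Phi(v_\alpha,v_\beta)=\Phi(v_\beta,v_\alpha)$ by recursion on $\beta$, and for fixed $\beta$ by recursion on $\alpha<\beta$, so that

$$\Phi(v_\alpha+x_{\alpha,k},\,v_\beta+x_{\beta,n})=1,\qquad\text{where }(k,n)=d\{\alpha,\beta\}.$$

In the expansion of the left side, $\Phi(v_\alpha,v_\beta)$ has coefficient $1$, and all other terms have already been defined. So the equation can be solved.

Suppose that $U$ and $U^\perp$ both have uncountable dimension. Considering leading indices, we find $k$, $n$ and uncountable sets $A$, $B$ such that $v_\alpha+x_{\alpha,k}\in U$ for $\alpha\in A$ and $v_\beta+x_{\beta,n}\in U^\perp$ for $\beta\in B$. A pair $\alpha<\beta$ from $A\times B$ with colour $(k,n)$ gives a contradiction. $\square$

For dimension $\aleph_2$ we need a standard fact, familiar from the construction of Aronszajn trees.

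**Lemma.** *There are injections $i_\beta:\beta\to\omega_1$, for $\beta<\omega_2$, such that $i_\beta{\restriction}\gamma$ and $i_\gamma$ differ at only countably many points whenever $\gamma<\beta$.*

**Proof.** We proceed by recursion, keeping the ranges nonstationary. At a successor step we add one new value.

Let $\beta$ be a limit, and let $\langle\beta_\xi:\xi<\operatorname{cf}\beta\rangle$ be increasing, continuous and cofinal in $\beta$, with $\beta_0=0$. The set $R$ of all $\alpha$ which lie in $\operatorname{ran}i_{\beta_{\xi+1}}$ for some $\xi<\alpha$ is nonstationary. Choose pairwise disjoint countably infinite sets $T_\xi\subseteq\omega_1\setminus R$ with nonstationary union.

Define $i_\beta$ on $[\beta_\xi,\beta_{\xi+1})$ by recursion on $\xi$. Keep the value $i_{\beta_{\xi+1}}(\zeta)$ unless it is at most $\xi$ or has already been used, and map the remaining $\zeta$ injectively into $T_\xi$. Inductively, $i_\beta$ and $i_{\beta_{\xi+1}}$ differ at only countably many points below $\beta_\xi$. So only countably many $\zeta$ remain at each step, and the recursion goes through. The range of $i_\beta$ lies in $R\cup\bigcup_\xi T_\xi$. $\square$

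**Theorem 2.** *There is an $\omega_1$-Gross space of dimension $\aleph_2$ over $F$.*

**Proof.** Let $E$ have the basis $\langle e_\zeta:\zeta<\omega_2\rangle$, and let $E_\beta=\operatorname{span}\{e_\zeta:\zeta<\beta\}$. Let $\pi_\beta:E_\beta\to V$ be the linear injection with $\pi_\beta(e_\zeta)=v_{i_\beta(\zeta)}$. For each $\alpha<\omega_1$ enumerate

$$V_\alpha\times V_\alpha=\{(x_{\alpha,n},y_{\alpha,n}):n<\omega\}.$$

Let $d:\omega_2\times\omega_1\to\omega$ be as in the Corollary in §2.

Suppose that $\Phi$ has been defined on $E_\beta$. Put $\Phi(e_\beta,e_\beta)=0$, and define $\Phi(e_\zeta,e_\beta)=\Phi(e_\beta,e_\zeta)$ for $\zeta<\beta$ by recursion on $\alpha=i_\beta(\zeta)$. Let $n=d(\beta,\alpha)$. If there are $x,y\in E_\beta$ with $\pi_\beta(x)=x_{\alpha,n}$ and $\pi_\beta(y)=y_{\alpha,n}$, choose $\Phi(e_\zeta,e_\beta)$ so that

$$\Phi(e_\zeta+x,\,e_\beta+y)=1 .$$

This is possible because $\Phi(e_\zeta+x,y)$ and $\Phi(x,e_\beta)$ have already been defined. If there are no such $x,y$, put $\Phi(e_\zeta,e_\beta)=0$.

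Suppose for a contradiction that $\dim U=\aleph_1$ and $\dim U^\perp=\aleph_2$. Choose $\gamma<\omega_2$ with $U\subseteq E_\gamma$. Considering leading indices, we find a large set $B\subseteq\omega_2\setminus\gamma$ and vectors $y_\beta\in E_\beta$ with $e_\beta+y_\beta\in U^\perp$ for $\beta\in B$. Shrinking $B$, we find $y^*\in V$ and $\nu<\omega_1$ such that, for all $\beta\in B$:

(i) $\pi_\beta(y_\beta)=y^*$;

(ii) $i_\beta(\zeta)=i_\gamma(\zeta)$ whenever $\zeta<\gamma$ and $i_\gamma(\zeta)\ge\nu$.

Let $U'$ consist of those $u\in U$ for which the support of $\pi_\gamma(u)$ is disjoint from $\nu$. It has countable codimension in $U$, so $\dim U'=\aleph_1$. Consider the leading indices in $\pi_\gamma[U']$. We find an uncountable $A\subseteq\omega_1$ and $n<\omega$ such that, for all $\alpha\in A$,

$$v_\alpha+x_{\alpha,n}\in\pi_\gamma[U']\qquad\text{and}\qquad y_{\alpha,n}=y^* .$$

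There are $\beta\in B$ and $\alpha\in A$ with $d(\beta,\alpha)=n$. Let $e_\zeta+x\in U'$ be the preimage of $v_\alpha+x_{\alpha,n}$ under $\pi_\gamma$, where $i_\gamma(\zeta)=\alpha$. By (ii), $i_\beta(\zeta)=\alpha$ and $\pi_\beta(x)=x_{\alpha,n}$. By (i), $\pi_\beta(y_\beta)=y_{\alpha,n}$. The definition of $\Phi$ now gives

$$\Phi(e_\zeta+x,\,e_\beta+y_\beta)=1,$$

although the first vector lies in $U$ and the second in $U^\perp$. $\square$

This completes the proof of Theorem B.
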